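\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[subsection]
\newtheorem{pr}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem*{notat}{Notation}

\newcommand\q{\mathbb{Q}}
\newcommand\z{\mathbb{Z}}
\newcommand\com{\mathbb{C}}
\newcommand\af{\mathbb{A}}
\newcommand\p{\mathbb{P}}
\newcommand\gm{\mathbb{G}_m}
\newcommand\lef{\mathbb{L}}
\newcommand\one{\mathbf{1}}
\newcommand\kum{\mathcal{K}}
\newcommand\cu{\underline{C}}
\newcommand\chow{Chow}
\newcommand\rg{R\Gamma}
\DeclareMathOperator\homm{Hom}
\DeclareMathOperator\en{End}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\ch{CH}

\begin{document}

\title{Recovering Chow motives from their Grothendieck classes under the Lefschetz standard conjecture, and applications}
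\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We assume the Lefschetz standard conjecture for complex varieties, which is a special case of the Hodge conjecture. We deduce that a Chow motive with rational coefficients, over any field of characteristic $0$, is determined up to multiplicity by its class in the completed Grothendieck group. More precisely, if two motives have the same class, then each is a retract of a sum of copies of the other, and every additive functor to vector spaces takes isomorphic values on them. If one of them is finite-dimensional, they are isomorphic. Under the same assumption, $K$-equivalent varieties (for instance, birational Calabi--Yau varieties) therefore have isomorphic rational Chow groups, higher Chow groups and Griffiths groups. The proof constructs rank functions on $K_0$ from polynomial identities for rings of correspondences.
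\end{abstract}

\tableofcontents

\section*{Introduction}

One of the main consequences of the existence of the Chow weight structure is the isomorphism $K_0(\chow)\cong K_0(DM_{gm})$; see \cite{bws} and \cite{bzp}. It attaches to every variety a virtual Chow motive, first constructed in \cite{gs}. Many geometric arguments, such as stratifications and motivic integration, give identities between these virtual motives and nothing more. We ask what such an identity says about the motives themselves.

Two conjectures predict that it says everything. G\"ottsche \cite{got} conjectured that smooth projective varieties with the same class in the Grothendieck ring of varieties have isomorphic motives. Wang \cite{wang} conjectured the same for $K$-equivalent varieties, whose classes agree in the completed ring by a theorem of Kontsevich. Isomorphisms have been constructed for ordinary flops \cite{llw} and for birational hyperk\"ahler varieties \cite{rie}. Both conjectures would follow from the finite-dimensionality of all motives in the sense of Kimura and O'Sullivan \cite{kim}. Unconditionally, it is not even known that a Chow motive of class zero is zero.

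We obtain a large part of these conjectures from an assumption that concerns only homological equivalence.

\medskip
\noindent{\bf (Lef)} \emph{The Lefschetz standard conjecture holds for all smooth projective complex varieties.}
\medskip

Our main result (Theorem \ref{tmain}) says that under (Lef) two Chow motives with the same completed class are retracts of multiples of each other, and that no additive functor to vector spaces distinguishes them. The same holds modulo any additive subcategory.

This falls short of the two conjectures in two respects. It is conditional on (Lef). It also produces an actual isomorphism only when one of the two motives has a semilocal endomorphism ring, for example when it is finite-dimensional. On the other hand, nothing is assumed about the Chow groups of the auxiliary varieties that occur in the identity between the classes.

The argument has a geometric half and an algebraic half. We use (Lef) once, to show that the determinant of a generic cyclic cover comes from a constant motive. A degeneration then shows that all Chow motives are Schur-finite, so that their endomorphism rings satisfy polynomial identities. By Kaplansky's theorem, each simple module over such a ring gives an integer-valued rank function on $K_0(\chow)$. These functions are continuous, and there are enough of them.

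Several ideas are borrowed. Computing cycles on fibre powers of a universal family, in combination with (Lef), is Voisin's method \cite{voi}. Our count of these cycles imitates the moment computations for exponential sums, and our local monodromy calculation imitates those for middle convolution \cite{katz}. Obtaining a polynomial identity from an exponential bound goes back to Regev \cite{reg}.

The paper is organized as follows. In \S\ref{sprel} we collect the facts we need and prove the algebraic lemma. In \S\ref{smain} we give the geometric argument and deduce the main theorem. In \S\ref{sappl} we apply it to $K$-equivalence, to congruences modulo powers of the affine line, and to endomorphisms.

\begin{notat}
All fields have characteristic $0$. We write $DM(S)$ for the category of constructible \'etale motives over $S$ \cite{ayo,ayet}. The coefficient field is $\overline{\q}$ in \S\S\ref{skum}--\ref{sdet} and \S\S\ref{sgen}--\ref{sdeg}, and is $\q$ elsewhere unless we say otherwise. Chow groups have the same coefficients.

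For a variety $f:W\to\operatorname{Spec}k$ we set $\rg(W,F)=f_*F$ and $\rg_c(W,F)=f_!F$, and we omit $F=\one$. For smooth projective $X$ we write $h(X)=\rg(X)$. We put $\lef=\one(-1)[-2]$. The category $\chow(k)\subset DM(k)$ consists of the retracts of finite sums of objects $h(X)\otimes\lef^{j}$, $j\in\z$.

Traces and dimensions of motives are the categorical ones. An object is \emph{Schur-finite} if it is killed by some Schur functor $S_\lambda$. A \emph{PI ring} is a $\q$-algebra that satisfies a non-zero polynomial identity. A ring is \emph{semilocal} if its quotient by the Jacobson radical is semisimple Artinian.
\end{notat}

\section{Preliminaries: motives, nearby cycles, and rank functions}\label{sprel}

In \S\ref{sk0} we recall the Grothendieck group of Chow motives. In \S\ref{skum} we discuss Kummer motives and nearby cycles. In \S\ref{sdet} we state the one consequence of (Lef) that we use. In \S\ref{srank} we construct rank functions.

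\subsection{Chow motives and their classes}\label{sk0}

\begin{pr}\label{pbasic}
1. For $W$ smooth of pure dimension $e$ we have
$$\homm(\rg_c(W),\rg(W))=\ch^e(W\times W),$$
and the diagonal corresponds to the map forgetting supports. For $X,Z$ smooth, projective and connected we have
$$\homm(h(Z)\otimes\lef^{-i},h(X)\otimes\lef^{j})=\ch^{\dim Z-i-j}(Z\times X).$$

2. $K_0(\chow(k))\cong K_0(DM(k))$. The rule $[W]\mapsto[\rg_c(W)]$ is a ring homomorphism from $K_0(Var_k)$ that sends $[\af^1]$ to $[\lef]$. The class $[\rg_c(W)]$ is an integral combination of classes $[h(Z)]$ with $\dim Z\le\dim W$.

3. An object of $DM(k)$ that vanishes after an extension of the base field, or of the coefficient field, is zero.

4. Schur-finite objects form a thick tensor subcategory of $DM(k)$. If $S_\lambda M=0$ and $\mu\supset\lambda$, then $S_\mu M=0$.
\end{pr}
\begin{proof}
These facts are standard. Assertion 1 follows from Poincar\'e duality and the K\"unneth formula. For assertion 2 see \cite{bws} and \cite{gs}. Assertion 3 follows by spreading out, specializing, and taking traces. For assertion 4 see \cite[\S1]{delt} and \cite{maz}.
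\end{proof}

\begin{defi}
Let $F^m\subset K_0(\chow(k))$ be the subgroup generated by the classes of the retracts of $h(Z)\otimes\lef^{-i}$ with $i-\dim Z\ge m$.

Let $\cu\subset\chow(k)$ be a full additive subcategory. We write $M\equiv N\bmod\cu$ if, for every $m$, the element $[M]-[N]$ lies in the sum of $F^m$ and the subgroup generated by the classes of objects of $\cu$. For $\cu=0$ we write $M\equiv N$. This means that $M$ and $N$ have the same class in the completion of $K_0(\chow(k))$.

The factor category $\frac{\chow(k)}{\cu}$ is obtained by killing all morphisms that factor through objects of $\cu$.
\end{defi}

\subsection{Kummer motives and nearby cycles}\label{skum}

Let the base field $k$ be algebraically closed, and fix compatible systems of roots of unity in $k$ and in $\overline\q$. The direct image of $\one$ under the $m$-th power map of $\gm$ is a sum of rank one motives $\kum_a$, $a\in\frac1m\z/\z$. We have $\kum_a\otimes\kum_c\cong\kum_{a+c}$, and $\rg_c(\gm,\kum_a)=0$ for $a\ne0$. For a rational function $g$ we denote by $\kum_a(g)$ the pullback of $\kum_a$ to the open set where $g$ is a unit, extended by zero.

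\begin{lem}\label{lclean}
Let $T^\circ$ be an open subset of a variety $T$, let $G\in DM(T^\circ)$, and let $a\neq0$. Denote by $j$ the embedding $T^\circ\times\gm\to T\times\af^1$. Then $j_*(G\boxtimes\kum_a)$ vanishes on $T\times\{0\}$.
\end{lem}
\begin{proof}
Suppose $ma=0$. Our object is a non-trivial $\mu_m$-isotypic part of the direct image of $j_*(G\boxtimes\one)$ under the $m$-th power map of $\af^1$, which is finite. Let $G'$ be the direct image of $G$ on $T$. By smooth base change and purity, the restriction of $j_*(G\boxtimes\one)$ to $T\times\{0\}$ is an extension of $G'(-1)[-1]$ by $G'$. The group $\mu_m$ acts trivially on both terms.
\end{proof}

For a morphism $u:\mathcal X\to\af^1$, Ayoub constructed an exact nearby cycle functor $\Psi$ from motives on $\{u\ne0\}$ to motives on $\{u=0\}$. We use the following properties; see \cite[Chapter 3]{ayo} and \cite[\S\S10--11]{ayet}.

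\begin{pr}\label{pnear}
1. $\Psi$ commutes with proper direct images and smooth inverse images, and $\Psi(\one)=\one$ if $u$ is smooth.

2. $\Psi=\bigoplus_{c\in\q/\z}\Psi^c$, where
$$\Psi^c(F)=i^*j_*\bigl(F\otimes\kum_{-c}(u)\otimes u^*\mathcal Log\bigr).$$
Here $i$ and $j$ are the embeddings of $\{u=0\}$ and $\{u\ne0\}$, and $\mathcal Log$ is a colimit of iterated extensions of Tate twists of $\one$. In particular, $\Psi^c(F)$ vanishes wherever $i^*j_*(F\otimes\kum_{-c}(u))$ does.

3. For $\mathcal X=\af^1$ one obtains a symmetric monoidal functor from $DM(k(u))$ to $\q/\z$-graded objects of $DM(k)$. It sends a constant motive to itself, placed in degree $0$.
\end{pr}

The grading is the decomposition under the deck transformations of the covers $u\mapsto u^m$ that enter the definition of $\Psi$. A rank one Artin motive over $k(u)$ becomes some $\kum_c$ on a punctured \'etale neighbourhood of $0$. Hence its nearby cycles are concentrated in a single degree.

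\subsection{A consequence of the Lefschetz standard conjecture}\label{sdet}

Andr\'e proved the following \cite[Th\'eor\`eme 0.5]{and}. Let $f:\mathcal Y\to S$ be smooth and projective, where $S$ is a connected complex variety. If a global section of $R^{2i}f_*\q(i)$ is motivated at one point, then it is motivated at every point. Under (Lef), motivated classes are algebraic. The statement extends to $\overline\q$-coefficients by linearity.

\begin{pr}\label{pdet}
Assume (Lef). Let $K$ be the function field of a complex variety, and let $Q\in\chow(K)$ have Betti realization of total rank one. Then there exist $D\in\chow(\com)$, a rank one Artin motive $A$ over $K$, and an endomorphism of $Q$ that factors through $D_K\otimes A$ and acts as the identity on the realization.
\end{pr}
\begin{proof}
Spread $Q$ out to a relative projector on a smooth projective family over a smooth connected $S$. Its realization is a rank one local subsystem of the cohomology of this family. Hence its monodromy character $\chi$ has finite order \cite[Corollaire 4.2.8(iii)]{hodge}. Let $S'\to S$ be a connected finite \'etale cover that trivializes $\chi$, and let $D$ be the fibre of $Q$ at a point $s_0\in S'(\com)$.

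The identity of $D$ extends to mutually inverse flat families of isomorphisms between the realizations of $D$ and of $Q_s$, $s\in S'$. These are flat families of cohomology classes that are algebraic at $s_0$. So they are algebraic at all points. By the countability of the set of components of the relative Hilbert scheme, they are induced by morphisms $\delta:D\to Q$ and $\delta':Q\to D$ over a finite Galois extension of $K$.

The Galois group acts on the classes of $\delta$ and $\delta'$ by the two characters $\chi^{\pm1}$. Replace $\delta$ and $\delta'$ by the corresponding isotypic components; this does not change their classes. They now descend to morphisms $D_K\otimes A\to Q$ and $Q\to D_K\otimes A$, where $A$ is the Artin motive of $\chi$. We take $\delta\delta'$.
\end{proof}

\subsection{The main algebraic lemma}\label{srank}

We recall Kaplansky's theorem \cite{kap}: a simple module over a PI ring has finite dimension over its division ring of endomorphisms.

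\begin{pr}\label{prank}
Let $\underline A$ be an idempotent complete $\q$-linear additive category in which all endomorphism rings are PI. Let $P$ be an object, let $S$ be a simple left module over $R=\en(P)$, and put $\Delta=\en_R(S)$. Then there is a homomorphism $\rho_S:K_0(\underline A)\to\z$ with the following properties.

1. If $e\in R$ is an idempotent, then $\rho_S([\operatorname{Im}e])=\dim_\Delta eS$.

2. If every endomorphism of $P$ that factors through $Q$ kills $S$, then $\rho_S([Q])=0$.
\end{pr}
\begin{proof}
Define
$$\Phi(Q)=\bigl(\homm(P,Q)\otimes_RS\bigr)\big/\{v:\ gv=0\text{ for all }g\in\homm(Q,P)\}.$$
This is an additive functor to $\Delta$-vector spaces, and $\Phi(P)=S$. It vanishes on the objects $Q$ described in assertion 2. We want to set $\rho_S([Q])=\dim_\Delta\Phi(Q)$, so it remains to check that this dimension is finite.

Since $\Phi(Q)$ is a summand of $\Phi(P\oplus Q)$, we may assume that $P$ is a summand of $Q$. Let $v\in\Phi(Q)$ be non-zero. Then $gv\ne0$ for some $g:Q\to P$, and $Rgv=S$. Therefore
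$$\en(Q)v\supset\homm(P,Q)S=\Phi(Q).$$
So $\Phi(Q)$ is a simple $\en(Q)$-module. An endomorphism of this module preserves the summand $S$ and is determined by its restriction to $S$. Hence the ring of these endomorphisms is $\Delta$, and Kaplansky's theorem applies.
\end{proof}

\section{Polynomial identities and the main theorem}\label{smain}

In \S\ref{sgen} we compute the endomorphisms of small tensor powers of a generic twisted motive. In \S\ref{sdeg} we degenerate this motive and show that certain twisted motives are finite-dimensional. In \S\ref{spi} we remove the twist and obtain polynomial identities. The main theorem follows in \S\ref{sres}.

\subsection{The generic twisted motive}\label{sgen}

Let $X$ be a connected smooth projective complex variety of dimension $n\ge1$. Let $L$ be a very ample line bundle, and let $z\in H^0(X,L)$ have a smooth zero divisor. Put $U=X\setminus\{z=0\}$. Fix $d\geq1$, a prime $\ell>d$, and $a\in\q/\z$ of order $\ell$.

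Regard $V=H^0(X,L^d)$ as an affine space. Let $K=\com(V)$, and let $s\in V(K)$ be the generic section. Put $U^\circ=U_K\setminus\{s=0\}$ and
$$M=\rg_c\bigl(U^\circ,\kum_a(s/z^d)\bigr)[n].$$

\begin{pr}\label{pgen}
1. $M[-n]$ is a Chow motive. The realization of $M$ is concentrated in degree $0$. Its rank $B$ does not depend on $\ell$ or $a$, and tends to infinity with $d$.

2. If $2q\le d+1$ and $q<\ell$, then $\en(M^{\otimes q})$ is spanned by the permutations of the factors.
\end{pr}
\begin{proof}
1. The divisor $\{sz=0\}$ has simple normal crossings, and the exponents $a$ and $-da$ along its components are non-zero. Lemma \ref{lclean}, applied \'etale locally, shows that
\begin{equation}\label{eclean}
\rg_c(U^\circ,\kum_a(s/z^d))\to\rg(U^\circ,\kum_a(s/z^d))
\end{equation}
is an isomorphism. Let $Y\to U^\circ$ be the \'etale cover $v^\ell=s/z^d$, and let $\overline Y$ be a smooth projective compactification of $Y$. The map (\ref{eclean}) is an isotypic part of the composite $\rg_c(Y)\to h(\overline Y)\to\rg(Y)$. So $M[-n]$ is a retract of $h(\overline Y)$.

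Since $U^\circ$ is affine, Artin vanishing and (\ref{eclean}) show that the realization of $M$ lies in degree $0$. With $H=c_1(L)$, its rank is
$$B=(-1)^n\chi(U^\circ)=(-1)^n\int_X\frac{c(T_X)}{(1+H)(1+dH)}.$$
This is a polynomial in $d$ with leading term $(H^n)d^n$.

2. By (\ref{eclean}) and Proposition \ref{pbasic}(1), $\en(M^{\otimes q})$ is the $\theta$-isotypic part of $\ch_{nq}(Y^{2q})$. Here $\theta$ is a character of $\mu_\ell^{2q}$ whose first $q$ components equal one non-trivial character and whose last $q$ components equal its inverse.

The variety $Y^{2q}$ is the generic fibre over $V$ of
$$T=\{(s,(\xi_i),(v_i))\in V\times U^{2q}\times\gm^{2q}:\ v_i^\ell=(s/z^d)(\xi_i)\text{ for all }i\}.$$
So it suffices to find generators of the $\theta$-part of $\ch_{\dim V+nq}(T)$.

For a partition $\pi$ of $\{1,\dots,2q\}$, let $U_\pi\subset U^{2q}$ be the locus where $\xi_i=\xi_j$ exactly when $i$ and $j$ lie in the same block. Let $T_\pi$ be its preimage in $T$. For a block $\beta$ put
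$$\Gamma_\beta=\{(v_i)\in\gm^\beta:\ \text{all the }v_i^\ell\text{ are equal}\}.$$
Any $d+1$ distinct points impose independent conditions on $V$. Hence $T_\pi\to U_\pi\times\prod_\beta\Gamma_\beta$ is an equivariant affine bundle of rank $\dim V-|\pi|$, where $|\pi|$ is the number of blocks. In particular $\dim T_\pi=\dim V+n|\pi|$.

The diagonal subgroup $\mu_\ell\subset\mu_\ell^\beta$ acts on $\Gamma_\beta$ through the connected group $\gm$. So it acts trivially on the Chow groups of the base of this bundle, and hence on those of $T_\pi$. Since $q<\ell$, the $\theta$-part of $\ch_*(T_\pi)$ vanishes unless each block contains equally many indices $\le q$ and $>q$.

In the remaining cases $|\pi|\le q$. Then $T_\pi$ carries cycles of dimension $\dim V+nq$ only if $|\pi|=q$, that is, only if $\pi$ is the graph of a permutation. For such $\pi$ these cycles are combinations of the components of $T_\pi$, which $\mu_\ell^{2q}$ permutes transitively. The closure of one of them has the graph of the permutation on $Y^q$ as its generic fibre. The localization sequences for the strata $T_\pi$ now give the result.
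\end{proof}

\subsection{Degenerating the determinant}\label{sdeg}

\begin{pr}\label{ptwist}
Assume (Lef). Let $X$ be smooth, projective and geometrically connected of dimension $n\geq1$ over a field containing all roots of unity. Let $x,z$ be sections of a very ample $L$ whose zero divisors are smooth and transversal. For $\alpha\in\q/\z$ put
$$M_0=\rg_c\bigl(X\setminus\{xz=0\},\kum_\alpha(x/z)\bigr)[n],\qquad b=(-1)^n\chi(X\setminus\{xz=0\}).$$
If the order of $\alpha$ is a sufficiently large prime, then $\Lambda^{b+1}M_0=0$.
\end{pr}
\begin{proof}
By Proposition \ref{pbasic}(3) we may assume that the base field is $\com$. As in Proposition \ref{pgen}(1), we have $\dim M_0=b\ge0$ for $\alpha\neq0$.

The order of the following choices matters. Put $q=b+1$. Choose $d\ge2q-1$ so large that $B\ge q$. Then let $\ell>\max(B,d)$ be any prime. Given $\alpha$ of order $\ell$, choose $a$ of order $\ell$ with $da=\alpha$. Let $M$ be the motive of \S\ref{sgen}.

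\smallskip
\emph{Step 1: the determinant and its partial traces.}
The object $\Lambda^BM$ is a shift of a Chow motive, and its realization has rank one and lies in degree $0$. Proposition \ref{pdet} gives $\varepsilon\in\en(\Lambda^BM)$ with $\tr\varepsilon=1$ that factors through a shift of $D_K\otimes A$. We regard $\varepsilon$ as an endomorphism of $M^{\otimes B}$.

For $1\le j\le q$, let $\varepsilon_j\in\en(M^{\otimes j})$ be the partial trace of $\varepsilon$ over the last $B-j$ factors. Let $e_j$ be the antisymmetrizer of $M^{\otimes j}$. Then $\varepsilon_j=e_j\varepsilon_je_j$, so $\varepsilon_j$ is a scalar multiple of $e_j$ by Proposition \ref{pgen}(2). Comparing traces, we get
\begin{equation}\label{epart}
\varepsilon_j=\binom Bj^{-1}e_j\qquad(1\le j\le q).
\end{equation}
This identity holds modulo rational equivalence, although $\varepsilon$ was specified only by its realization.

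\smallskip
\emph{Step 2: a degeneration with two exponents.}
Let $k'$ be an algebraic closure of $\com(V)$, and let $y\in V(k')$ be the generic section. The zero divisors of $x$, $y$ and $z$ form a simple normal crossings divisor. The section $x^d+u^dy\in V(k'(u))$ is generic over $\com$, so it defines an embedding $K\to k'(u)$. We extend $M$ and $\varepsilon$ along it. Then
$$\Psi^c(M)=\rg(X_{k'},\Psi^cF)[n],\qquad F=\kum_a\bigl((x^d+u^dy)/z^d\bigr).$$
We claim that
\begin{equation}\label{etwo}
\Psi^0(M)=(M_0)_{k'},\qquad\Psi^c(M)=0\ \text{ for }c\ne0,\alpha.
\end{equation}
To prove this we compute $\Psi^cF$ on three subsets of $X$.

Over $\{xz\ne0\}$, the motive $F$ extends across $u=0$ as a summand of the direct image of $\one$ from a finite \'etale cover. So on this set $\Psi^0F=\kum_\alpha(x/z)$, and $\Psi^cF=0$ for $c\ne0$.

Near any other point, trivialize $L$. Those among $x,y,z$ that vanish at the point are part of a system of coordinates. If $y$ does not vanish there, we may arrange \'etale locally that $y=1$. Kummer motives of units are \'etale locally trivial.

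Consequently, near a point of $\{z=0\}$ the motive $F\otimes\kum_{-c}(u)$ is a smooth inverse image of an external product with $\kum_{-\alpha}(z)$. By Lemma \ref{lclean} and Proposition \ref{pnear}(2), all the $\Psi^cF$ vanish on $\{z=0\}$.

Near a point of $\{x=0,\ z\ne0\}$, the motive $F\otimes\kum_{-c}(u)$ is a smooth inverse image of $\kum_a(x^d+u^dy)\otimes\kum_{-c}(u)$. Here $x$ and $u$ are coordinates, and $y$ is either a third coordinate or equal to $1$. Blow up $\{x=u=0\}$. In the charts $x=ux'$ and $u=xu'$ our motive becomes, respectively,
$$\kum_a(x'^d+y)\boxtimes\kum_{\alpha-c}(u)\quad\text{and}\quad\bigl(\kum_a(1+u'^dy)\otimes\kum_{-c}(u')\bigr)\boxtimes\kum_{\alpha-c}(x).$$
If $c\ne\alpha$, its direct image from $\{u\neq0\}$ vanishes on the exceptional divisor by Lemma \ref{lclean}. By proper base change, $\Psi^cF$ then vanishes on $\{x=0,\ z\ne0\}$. This proves (\ref{etwo}).

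\smallskip
\emph{Step 3: counting factors.}
We omit the subscript $k'$ and write $\Psi(M)=M_0\oplus M_1$, where $M_1$ has degree $\alpha$. Then
$$\Psi(M)^{\otimes B}=\bigoplus_{I\subset\{1,\dots,B\}}M_I,$$
where $M_I$ has the factor $M_0$ in the positions belonging to $I$ and $M_1$ in the others. The degree of $M_I$ is $(B-|I|)\alpha$. Since $\ell>B$, this degree determines $|I|$.

The graded morphism $\Psi(\varepsilon)$ factors through a shift of $D\otimes\Psi(A)$, which is concentrated in one degree. So there is a single integer $r$ such that the diagonal block $\varepsilon_I\in\en(M_I)$ of $\Psi(\varepsilon)$ vanishes unless $|I|=r$.

We determine $r$. Since $\varepsilon$ commutes with permutations, $\tr\varepsilon_I$ depends only on $|I|$. Moreover $\sum_I\tr\varepsilon_I=1$. Hence the $M_0$-block of $\Psi(\varepsilon_1)$ has trace
$$\sum_{I\ni1}\tr\varepsilon_I=r/B.$$
By (\ref{epart}) this trace equals $b/B$. Thus $r=b$.

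Finally, the $M_0^{\otimes q}$-block of $\Psi(\varepsilon_q)$ is a sum of partial traces of the $\varepsilon_I$ with $I\supset\{1,\dots,q\}$. All of these vanish, because $q>r$. By (\ref{epart}), the same block is a non-zero multiple of the antisymmetrizer of $M_0^{\otimes q}$. So $\Lambda^qM_0=0$ over $k'$, and hence over $\com$.
\end{proof}

\subsection{Polynomial identities for correspondences}\label{spi}

\begin{pr}\label{ppi}
Assume (Lef). Then every $P\in\chow(k)$ is Schur-finite, and $\en(P)$ is a PI ring.
\end{pr}
\begin{proof}
For the first assertion it suffices, by Proposition \ref{pbasic}(3,4), to treat $h(X)$ for a connected smooth projective complex $X$, with coefficients in $\overline\q$. We use induction on $n=\dim X$; the case $n=0$ is clear.

Choose general sections $z,w$ of a very ample line bundle. Put $Y=\{z=0\}$ and $Z=\{z=w=0\}$. Let $\widetilde X$ be the blow-up of $X$ along $Z$, and let $\pi=w/z:\widetilde X\to\p^1$. This morphism is smooth along $\pi^{-1}(\infty)=Y$.

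We apply Proposition \ref{ptwist} over $\com(u)$ to the sections $x=z+uw$ and $z$. For a suitable $\alpha\ne0$ it shows that
$$N=\rg_c\bigl((X\setminus Y)_{\com(u)},\kum_\alpha(1+uw/z)\bigr)$$
is Schur-finite. Since $\Psi$ is monoidal, $\Psi(N)$ is Schur-finite too.

Let $\lambda$ be the coordinate on $\af^1\subset\p^1$, and let $G=\kum_\alpha(1+u\lambda)$, extended by zero to $\p^1\times\gm$. The complement of $X\setminus Y$ in $\pi^{-1}(\af^1)$ is $Z\times\af^1$. It contributes nothing to the cohomology of $\pi^*G$, because $\rg_c(\gm,\kum_\alpha)=0$. So $N=\rg(\widetilde X_{\com(u)},\pi^*G)$.

On $\widetilde X\setminus Y$ we have $\Psi(\pi^*G)=\one$. Since $\pi$ is smooth along $Y$, the restriction of $\Psi(\pi^*G)$ to $Y$ is constant, with value $C=\Psi(G)_\infty$. We obtain a distinguished triangle
$$\rg_c(\widetilde X\setminus Y)\to\Psi(N)\to h(Y)\otimes C.$$
The same triangle for the identity of $\p^1$ has middle term zero, so $C\cong\lef[1]$. By induction $h(Y)$ is Schur-finite. Hence so are $\rg_c(\widetilde X\setminus Y)$, then $h(\widetilde X)$, and finally its retract $h(X)$.

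Now we prove the second assertion. Choose $m\geq1$ such that $S_\mu P=0$ for every $\mu$ containing the $(m+1)\times(m+1)$ square. These are exactly the Schur functors that kill the super vector space $\q^{m|m}$ \cite[1.9]{delt}. So the image of $\q[\mathfrak S_r]$ in $\en(P^{\otimes r})$ is a quotient of its image in $\en((\q^{m|m})^{\otimes r})$, and has dimension at most $(2m)^{2r}$.

Take $r$ with $(r-1)!>(2m)^{2r}$. Then the $r$-cycles satisfy a non-trivial linear relation $\sum c_\sigma\sigma=0$ on $P^{\otimes r}$. Compose it with $f_1\otimes\dots\otimes f_{r-1}\otimes\operatorname{id}$, where $f_i\in\en(P)$, and take the partial trace over the first $r-1$ factors. Each $r$-cycle gives the product of the $f_i$ in some order, and different cycles give different orders. The result is a non-zero multilinear identity for $\en(P)$.
\end{proof}

\subsection{The main result}\label{sres}

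\begin{theo}\label{tmain}
Assume (Lef). Let $k$ be a field of characteristic $0$, let $\cu\subset\chow(k)$ be a full additive subcategory, and suppose that $M\equiv N\bmod\cu$.

1. There exist $r\ge1$ and $C\in\cu$ such that $N$ is a retract of $M^{\oplus r}\oplus C$ and $M$ is a retract of $N^{\oplus r}\oplus C$.

2. Let $G$ be an additive functor, covariant or contravariant, from $\chow(k)$ to $\q$-vector spaces. If $G$ vanishes on $\cu$, then $G(M)\cong G(N)$.

3. If the endomorphism ring of $M$ in $\frac{\chow(k)}{\cu}$ is semilocal, then $M$ and $N$ are isomorphic in this category. In particular, if $M\equiv N$ and $M$ is finite-dimensional, then $M\cong N$.
\end{theo}
\begin{proof}
Put $P=M\oplus N$. Let $\overline R$ be the quotient of $\en(P)$ by the ideal of endomorphisms that factor through $\cu$. Let $e$ and $e'=1-e$ be the projectors onto $M$ and $N$.

Let $S$ be a simple $\overline R$-module, with endomorphism ring $\Delta$. Propositions \ref{ppi} and \ref{prank} give a homomorphism $\rho_S:K_0(\chow(k))\to\z$, and it vanishes on the classes of objects of $\cu$. By Proposition \ref{pbasic}(1) there is an $m$, depending only on $P$, such that $\homm(h(Z)\otimes\lef^{-i},P)=0$ whenever $i-\dim Z\ge m$. So $\rho_S$ also vanishes on $F^m$. It follows that
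\begin{equation}\label{erank}
\dim_\Delta eS=\dim_\Delta e'S\quad\text{for every simple $\overline R$-module $S$.}
\end{equation}

1. Suppose that $\overline Re\overline R\ne\overline R$. Then some simple $\overline R$-module $S$ has $eS=0$. By (\ref{erank}) also $e'S=0$, so $S=0$, which is absurd. Hence $1\in\overline Re\overline R$. This says that the identity of $P$ factors through $M^{\oplus r}\oplus C$ for some $r$ and some $C\in\cu$. The same argument applies to $e'$.

2. By assertion 1, each of $G(M)$ and $G(N)$ embeds into a finite power of the other. So if one of them has infinite dimension, their dimensions are the same cardinal.

Otherwise $G(P)$ is a finite-dimensional $\overline R$-module; in the contravariant case we replace it by its dual. Apply (\ref{erank}) to the factors of a composition series. This gives $\dim_\q G(M)=\dim_\q G(N)$.

3. By the proof of assertion 1, $\overline R$ is Morita equivalent to $e\overline Re$. So it is semilocal. By (\ref{erank}), the projective modules $\overline Re$ and $\overline Re'$ are isomorphic modulo the Jacobson radical. By Nakayama's lemma they are isomorphic, and this gives the required isomorphism.

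If $M$ is finite-dimensional, its numerically trivial endomorphisms form a nil ideal \cite{kim}, and the quotient by this ideal is semisimple \cite{jan}. Hence $\en(M)$ is semilocal.
\end{proof}

\begin{rema}
1. We used (Lef) only in Proposition \ref{pdet}, and only for the determinants $\Lambda^BM$ of \S\ref{sdeg}. So the theorem holds as soon as these particular classes are algebraic.

2. Our argument does not prove the Kimura--O'Sullivan conjecture. The distinguished triangles in \S\ref{spi} preserve Schur-finiteness, but need not preserve finite-dimensionality.

3. Over a PI ring, projective modules with the same ranks at all simple modules need not be isomorphic; invertible ideals of a Dedekind domain are an example. So removing the hypothesis of assertion 3 requires further information on rings of correspondences. Note also that the isomorphisms of assertion 2 are not canonical.
\end{rema}

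\section{Applications}\label{sappl}

Throughout this section we assume (Lef), and all varieties are smooth and projective over a field $k$ of characteristic $0$. In \S\ref{skeq} we treat the conjectures of Wang and G\"ottsche. In \S\ref{scong} we deduce statements on Chow groups from congruences in $K_0(Var_k)$. In \S\ref{send} we consider endomorphisms.

\subsection{$K$-equivalent varieties}\label{skeq}

Recall that $X$ and $Y$ are \emph{$K$-equivalent} if there are birational morphisms $Z\to X$ and $Z\to Y$ from a smooth projective $Z$ with $K_{Z/X}=K_{Z/Y}$. Birational varieties with nef canonical classes are $K$-equivalent.

\begin{coro}\label{ckeq}
Suppose that $X$ and $Y$ are $K$-equivalent, or that they have the same class in $K_0(Var_k)[[\af^1]^{-1}]$.

1. Each of $h(X)$ and $h(Y)$ is a retract of a finite sum of copies of the other.

2. For every field extension $K/k$ and all $i,j$ we have
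$$\ch^i(X_K,j)_\q\cong\ch^i(Y_K,j)_\q.$$
If $k=\com$, the rational Griffiths groups of $X$ and $Y$ are also isomorphic in every codimension.

3. If $h(X)$ is finite-dimensional, then $h(X)\cong h(Y)$.
\end{coro}
\begin{proof}
By Kontsevich's change of variables formula (see \cite{dl} and \cite{loo}), $K$-equivalent varieties have the same class in the completion of $K_0(Var_k)[[\af^1]^{-1}]$ with respect to dimension. So in both cases $h(X)\equiv h(Y)$, by Proposition \ref{pbasic}(2). The groups in assertion 2 are the values of additive functors on $\chow(k)$. We apply Theorem \ref{tmain} with $\cu=0$.
\end{proof}

\begin{rema}
By assertion 1, every property of motives that passes to finite sums and retracts is invariant under $K$-equivalence. Examples are being of abelian type, the Beilinson--Soul\'e vanishing, and the smash-nilpotence of numerically trivial cycles of a given codimension.
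\end{rema}

\subsection{Congruences and Chow groups of small dimension}\label{scong}

Taking $N=0$ in Theorem \ref{tmain}(1), we see that membership in an additive subcategory closed under retracts can be tested in the Grothendieck group.

\begin{coro}
1. If $[X]\in K_0(Var_k)$ is a polynomial in $[\af^1]$, then $h(X)$ is a direct sum of powers of $\lef$.

2. Let $c\ge1$, and suppose that $[X]-[\p^{c-1}]$ is divisible by $[\af^1]^c$ in $K_0(Var_k)$. Then $\ch_i(X_K)_\q\cong\q$ for $0\le i<c$ and every field extension $K/k$.
\end{coro}
\begin{proof}
1. Let $\cu$ consist of the finite sums of powers of $\lef$. This category is closed under retracts, and $h(X)\equiv0\bmod\cu$.

2. Let $\cu$ consist of the motives $h(Z)\otimes\lef^c$, with $Z$ not necessarily connected. Then $h(X)\equiv h(\p^{c-1})\bmod\cu$. The functor $M\mapsto\homm(M_K,\lef^i)$ sends $h(X)$ to $\ch_i(X_K)_\q$, and it vanishes on $\cu$ for $i<c$. We apply Theorem \ref{tmain}(2).
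\end{proof}

\subsection{Endomorphisms}\label{send}

\begin{coro}
No Chow motive is isomorphic to a proper direct summand of itself. If $X$ is connected and $f:X\to X$ is surjective, then $f^*$ is an automorphism of $h(X)$, and hence of all the groups $\ch^i(X,j)_\q$.
\end{coro}
\begin{proof}
If $M\cong M\oplus T$, then $T\equiv0$, so $T=0$ by Theorem \ref{tmain}(1). Since $f_*f^*=\deg f$, the endomorphism $f^*$ of $h(X)$ is a split monomorphism. Its cokernel vanishes by the first assertion.
\end{proof}

\begin{thebibliography}{99}

\bibitem{and} Y. Andr\'e, Pour une th\'eorie inconditionnelle des motifs, Publ. Math. IH\'ES 83 (1996), 5--49.

\bibitem{ayo} J. Ayoub, Les six op\'erations de Grothendieck et le formalisme des cycles \'evanescents dans le monde motivique I, II, Ast\'erisque 314, 315 (2007).

\bibitem{ayet} J. Ayoub, La r\'ealisation \'etale et les op\'erations de Grothendieck, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014), 1--145.

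\bibitem{bws} M.V. Bondarko, Weight structures vs. $t$-structures; weight filtrations, spectral sequences, and complexes (for motives and in general), J. K-Theory 6 (2010), 387--504.

\bibitem{bzp} M.V. Bondarko, $\z[1/p]$-motivic resolution of singularities, Compos. Math. 147 (2011), 1434--1446; arXiv:1002.2651.

\bibitem{hodge} P. Deligne, Th\'eorie de Hodge II, Publ. Math. IH\'ES 40 (1971), 5--57.

\bibitem{delt} P. Deligne, Cat\'egories tensorielles, Mosc. Math. J. 2 (2002), 227--248.

\bibitem{dl} J. Denef, F. Loeser, Germs of arcs on singular algebraic varieties and motivic integration, Invent. Math. 135 (1999), 201--232.

\bibitem{gs} H. Gillet, C. Soul\'e, Descent, motives and $K$-theory, J. Reine Angew. Math. 478 (1996), 127--176.

\bibitem{got} L. G\"ottsche, On the motive of the Hilbert scheme of points on a surface, Math. Res. Lett. 8 (2001), 613--627.

\bibitem{jan} U. Jannsen, Motives, numerical equivalence, and semi-simplicity, Invent. Math. 107 (1992), 447--452.

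\bibitem{kap} I. Kaplansky, Rings with a polynomial identity, Bull. Amer. Math. Soc. 54 (1948), 575--580.

\bibitem{katz} N. Katz, Rigid local systems, Ann. of Math. Studies 139, Princeton University Press, 1996.

\bibitem{kim} S.-I. Kimura, Chow groups are finite dimensional, in some sense, Math. Ann. 331 (2005), 173--201.

\bibitem{llw} Y.-P. Lee, H.-W. Lin, C.-L. Wang, Flops, motives, and invariance of quantum rings, Ann. of Math. 172 (2010), 243--290.

\bibitem{loo} E. Looijenga, Motivic measures, Ast\'erisque 276 (2002), 267--297.

\bibitem{maz} C. Mazza, Schur functors and motives, K-Theory 33 (2004), 89--106.

\bibitem{reg} A. Regev, Existence of identities in $A\otimes B$, Israel J. Math. 11 (1972), 131--152.

\bibitem{rie} U. Rie\ss, On the Chow ring of birational irreducible symplectic varieties, Manuscripta Math. 145 (2014), 473--501.

\bibitem{voi} C. Voisin, The generalized Hodge and Bloch conjectures are equivalent for general complete intersections, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013), 449--475.

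\bibitem{wang} C.-L. Wang, $K$-equivalence in birational geometry, arXiv:math/0204160.

\end{thebibliography}

\end{document}
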